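\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\tN}{\tilde{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A bilinear Carleson condition]{A sharp bilinear Carleson condition for the Dirichlet and regularity problems}
\author{Claude}
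\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL=\dv A\nabla$ be a real, possibly nonsymmetric, elliptic operator above a Lipschitz graph in $\R^{n+1}$, $n\ge1$. Let $\osc A(X)$ be the oscillation of $A$ in the ball $B(X,\delta(X)/2)$, where $\delta$ is the distance to the boundary, and let $\osc^\perp A(X)$ be its oscillation along the vertical segments of that ball. We prove that if
\[
\frac{\osc A(X)\,\osc^\perp A(X)}{\delta(X)}\,dX
\]
is a Carleson measure, then the harmonic measure of $\cL$ is in $A_\infty$ and the regularity problem is solvable in $L^p$ for $p$ near $1$. The known theorems for $t$-independent coefficients and for Dahlberg--Kenig--Pipher coefficients are the two extreme cases, and the condition is sharp along the scale that joins them. In particular, a Carleson condition on $(\osc^\perp A)^s/\delta$ is sufficient exactly when $s\le1$, so the tangential part of the Kenig--Pipher hypothesis cannot be dropped. We also show that finite $r$-variation in the vertical direction is sufficient for $r<2$ and is not sufficient for $r>2$.
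\end{abstract}
\maketitle

\section{Introduction and Background}

Given a Lipschitz function $\psi:\R^n\to\R$, $n\ge1$, let
\[
\Omega=\{X=(x,t)\in\R^{n+1}:t>\psi(x)\},\qquad \cL=\dv A\nabla ,
\]
where $A$ is a real $(n+1)\times(n+1)$ matrix with Borel entries such that
\begin{equation}\label{ell}
A(X)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(X)|\le\Lambda .
\end{equation}
We do not assume symmetry, and we put $\cL^*=\dv A^T\nabla$. We write $\delta(X)=\dist(X,\partial\Omega)$, $\sigma$ for surface measure, and $\omega^X=\omega^X_{\cL}$ for the harmonic measure of $\cL$. The nontangential maximal function is denoted by $N$, and $\tN$ is its variant in which point values are replaced by $L^2$ averages over the balls $B(X,\delta(X)/4)$.

\begin{definition}
We write $\omega_{\cL}\in A_\infty$ if there are $C,\theta>0$ such that
\[
\omega^{X_\Delta}(E)\le C\big(\sigma(E)/\sigma(\Delta)\big)^\theta
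\]
for every surface ball $\Delta$ and every Borel set $E\subset\Delta$. Here $X_\Delta$ lies above the center of $\Delta$, at a height equal to its radius. We say that $\mathcal D_q$ holds if $u(X)=\int g\,d\omega^X$ satisfies $\|Nu\|_q\le C\|g\|_q$ for all $g\in L^q(\sigma)$. We say that $\mathcal R_p$ holds if, for all $f\in C_c^\infty(\R^n)$, the finite energy solution with $u(x,\psi(x))=f(x)$ satisfies $\|\tN(\nabla u)\|_p\le C\|\nabla f\|_p$.
\end{definition}

The $A_\infty$ property is equivalent to the validity of $\mathcal D_q$ for all large $q$. See \cite{K,KKPT} for this fact and for the standard estimates on the Green function.

\begin{definition}
A measure $\nu\ge0$ in $\Omega$ is a Carleson measure if $\nu(B(Q,r)\cap\Omega)\le Cr^n$ for all $Q\in\partial\Omega$ and $r>0$. With $B_X=B(X,\delta(X)/2)$, the oscillation and the transversal oscillation of $A$ are
\begin{align*}
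\osc A(X)&=\sup\{|A(Y)-A(Z)|:Y,Z\in B_X\},\\
\osc^\perp A(X)&=\sup\{|A(y,s)-A(y,s')|:(y,s),(y,s')\in B_X\}.
\end{align*}
\end{definition}

Ellipticity alone allows $\omega_{\cL}$ to be singular \cite{CFK,MM}. Two kinds of hypotheses are known to prevent this. The first puts no restriction on the tangential behavior of the coefficients.

\begin{theorem}[\cite{HKMP1,HKMP2}]\label{tind}
If $A$ does not depend on $t$, then $\omega_{\cL}\in A_\infty$ and $\mathcal R_p$ holds for some $p>1$.
\end{theorem}

The symmetric case goes back to \cite{JK,KP93}, and the planar case to \cite{KKPT,KR}. The second kind of hypothesis restricts all directions equally.

\begin{theorem}[\cite{KP01,R,DHP,MPT}]\label{dkp}
If $(\osc A)^2\,dX/\delta$ is a Carleson measure, then $\omega_{\cL}\in A_\infty$ and $\mathcal R_p$ holds for some $p>1$.
\end{theorem}

Kenig and Pipher \cite{KP01} proved the $A_\infty$ property under the corresponding condition on $\nabla A$. Rios \cite{R} replaced the gradient by the oscillation and also considered nondivergence form operators. The regularity problem was solved in \cite{DHP,MPT}. The $A_\infty$ property is stable under two further operations.

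\begin{theorem}[\cite{FKP}; {\cite[Theorem 2.17]{HL}}]\label{pert}
Suppose that $\omega_{\cL}\in A_\infty$, that $A_1$ is elliptic, and that
\[
\sup_{B_X}\big(|A_1-A|^2+\delta^2|\mathbf b|^2\big)\,\frac{dX}{\delta(X)}
\]
is a Carleson measure. Then the harmonic measure of $\dv A_1\nabla+\mathbf b\cdot\nabla$ is in $A_\infty$.
\end{theorem}

Theorems \ref{tind} and \ref{dkp} have different proofs, and neither contains the other. Together they raise the question of how much regularity is really needed. Is it enough to assume the Carleson condition for $(\osc^\perp A)^2$? If not, how does tangential regularity compensate for a lack of transversal regularity? The closest earlier work that we know is due to Ulmer. He obtained the $A_\infty$ property under a mixed $L^1$--$L^\infty$ condition on $\partial_tA$ \cite{U1} and, in the half plane, under an $L^1$ Carleson condition on $\partial_tA$ \cite{U2}. We answer both questions in all dimensions.

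\section{Statement of the results}

\begin{theorem}\label{main}
Suppose that $A$ satisfies \eqref{ell} and that
\begin{equation}\label{prod}
\frac{\osc A(X)\,\osc^\perp A(X)}{\delta(X)}\,dX\quad\text{is a Carleson measure in }\Omega .
\end{equation}
Then $\omega_{\cL}$ and $\omega_{\cL^*}$ belong to $A_\infty$. Moreover, $\mathcal R_p$ holds for $\cL$ whenever $1<p<2$ and $\mathcal D_{p'}$ holds for $\cL^*$, hence for all $p>1$ close to $1$.
\end{theorem}

No smallness is required. Theorem \ref{tind} is the case $\osc^\perp A=0$, and Theorem \ref{dkp} follows because $\osc^\perp A\le\osc A$. Neither of them is used in the proof. Since $\osc A\le2\Lambda$, it also suffices that $\osc^\perp A\,dX/\delta$ be a Carleson measure. By Theorem \ref{pert}, the $A_\infty$ conclusion persists when a singular drift is added.

The same method applies to a second hypothesis, which compares the coefficients at distant heights.

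\begin{theorem}\label{var}
The conclusions of Theorem \ref{main} also hold if \eqref{prod} is replaced by the assumption that, for some $1\le r<2$,
\begin{equation}\label{rvar}
\sup_{0<t_0<\dots<t_m}\ \sum_{i=1}^m\ \sup_x\big|A(x,\psi(x)+t_i)-A(x,\psi(x)+t_{i-1})\big|^r<\infty .
\end{equation}
\end{theorem}

\subsection{Sharpness of the hypotheses}

\begin{theorem}\label{sharp}
Let $\Omega=\R^{n+1}_+$. Let $0<\beta\le\alpha\le1$ be continuous nondecreasing functions on $(0,1]$ such that $\beta(t)/\sqrt t$ is nonincreasing. Consider the elliptic matrices with $A=I$ for $t>1$ and
\[
\osc A(x,t)\le\alpha(t),\qquad \osc^\perp A(x,t)\le\beta(t),\qquad 0<t\le1 .
\]
If $\int_0^1\alpha\beta\,dt/t<\infty$, all of them satisfy $\omega_{\cL}\in A_\infty$. If $\int_0^1\alpha\beta\,dt/t=\infty$, there is a symmetric one for which $\omega_{\cL}$ is singular with respect to $\sigma$.
\end{theorem}

For example, if $\alpha=(2+\log\frac1t)^{-a}$ and $\beta=(2+\log\frac1t)^{-b}$ with $0\le a\le b\le1$, the threshold is $a+b=1$. The case $a=b$ is the classical one \cite{FKP}.

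\begin{corollary}\label{cor}
Let $n\ge1$.
\begin{enumerate}
\item The condition that $(\osc^\perp A)^s\,dX/\delta$ be a Carleson measure implies $\omega_{\cL}\in A_\infty$ for all $\cL$ if and only if $s\le1$.
\item There is a symmetric $A$ in $\R^{n+1}_+$ such that $t\sup_x|\partial_tA(x,t)|^2\,dx\,dt$ is a Carleson measure and $\omega_{\cL}\notin A_\infty$.
\item Theorem \ref{var} is false for every $r>2$.
\end{enumerate}
\end{corollary}

We do not decide the case $r=2$, and we do not treat nondivergence form operators. In view of the counterexamples in \cite{Mo}, Theorem \ref{main} has no general analog for the Neumann problem when $n\ge2$.

The proof constructs $n+1$ functions which play the role of the coordinates and solve the equation up to Carleson errors (Theorem \ref{almost}). They are built from resolvents of the horizontal part of $\cL$, frozen at height $t$. Such resolvent correctors are familiar in homogenization. The idea of bringing in the Kato square root estimate through a semigroup with a small parameter comes from \cite{HKMP1}, and frozen horizontal operators appear in \cite{U1}. Our normalization by the vertical flux is modeled on \cite{KP01}. The duality scheme for $\mathcal R_p$ is that of \cite{KP95}, as used in \cite{DHP,MPT,Fe}. The main new step is Theorem \ref{diag}, a form of the Kato estimate in which the coefficients change with the scale.

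\section{Preliminary results}

Assume \eqref{prod} or \eqref{rvar}. Implicit constants depend only on $n,\lambda,\Lambda,\|\nabla\psi\|_\infty$, the constants in the hypothesis, and the exponents involved. We put $e=e_{n+1}$, identify $\R^n$ with $e^\perp$, and split vectors as $W=(W^\parallel,W^\perp)$. Matrices carry the Euclidean norm, and $\cK$ is the compact convex set of real matrices satisfying \eqref{ell}. The Hardy--Littlewood maximal operator is $\mathcal M$. For $f\ge0$ on $\R^{n+1}_+$, let
\[
\|f\|_{\cC}=\sup_{B=B(x,r)\subset\R^n}\ \frac1{|B|}\int_0^r\!\!\int_Bf\,\frac{dy\,dt}t .
\]

The bi-Lipschitz map $(x,t)\mapsto(x,\psi(x)+t)$ reduces $\mathcal D_q$, $\mathcal R_p$ and the $A_\infty$ property to the same statements for $\dv\bA\nabla$ in $\R^{n+1}_+$, where
\[
\bA=JA_\flat J^T,\qquad A_\flat(x,t)=A(x,\psi(x)+t),\qquad J(x)=\begin{pmatrix}I&0\\-\nabla\psi(x)^T&1\end{pmatrix}.
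\]
Choose $c\in(0,1)$ so that this map sends $\{(y,s):|y-x|<ct,\ |\log(s/t)|<c\}$ into $B_X$, where $X=(x,\psi(x)+t)$. Fix $0\le\varrho\in C_c^\infty(-c,c)$ with integral one, and average in the vertical direction only:
\begin{equation}\label{moll}
\tA(x,t)=\int A_\flat(x,t\exp\tau)\,\varrho(\tau)\,d\tau .
\end{equation}
Then $\tA$ takes values in $\cK$, and $t\mapsto\tA(\cdot,t)$ is smooth in the supremum norm. For $K>0$ define
\begin{align*}
O_K(x,t)&=\sup_{y,z\in B(x,Kt)}|\tA(y,t)-\tA(z,t)|,\\
R_K(x,t)&=\sup_{y\in B(x,Kt)}\big(t|\partial_t\tA|+|\tA-A_\flat|\big)(y,t).
\end{align*}
We have $O_c\le\osc A(X)$ and $R_c\lesssim\osc^\perp A(X)$. Thus \eqref{prod} gives
\begin{equation}\label{flat}
\|O_cR_c\|_{\cC}+\|R_c^2\|_{\cC}\lesssim1 .
\end{equation}
Under \eqref{rvar} we have $\int_0^\infty\sup_xR_c^r\,dt/t\lesssim1$, so $\|R_c^2\|_{\cC}\lesssim1$ in this case too.

The two factors in \eqref{flat} are evaluated on the same small ball. The next lemma allows us to enlarge it.

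\begin{lemma}\label{tails}
Under \eqref{prod}, there is $N_0=N_0(n)$ such that $\|O_KR_K\|_{\cC}\lesssim K^{N_0}$ for all $K\ge1$.
\end{lemma}

\begin{proof}
Put $Tf(x,t)=t^{-n}\int_{B(x,2Kt)}f(z,t)\,dz$. Fubini's theorem gives $\|Tf\|_{\cC}\lesssim K^{2n}\|f\|_{\cC}$. If $|z-y|<ct$, then $R_c(z,t)$ dominates $(t|\partial_t\tA|+|\tA-A_\flat|)(y,t)$. Hence
\[
R_K^2\lesssim T(R_c^2),\qquad O_KR_K\lesssim T(O_{3K}R_c).
\]
It is therefore enough to bound $\|O_KR_c\|_{\cC}$ by a power of $K$.

Fix $x$ and write $\phi(t)=O_c(x,t)$, $\rho(t)=R_c(x,t)$ and $L=K/c$. Moving from height $t$ to height $Lt$ gives
\[
O_K(x,t)\le\phi(Lt)+2D(x,t),\qquad D(x,t)=\int_t^{Lt}R_K(x,s)\,\frac{ds}s .
\]
Consequently
\[
O_K\rho\le\phi\rho+2\rho^2+D^2+\big(\phi(Lt)-\phi(t)\big)_+^2 .
\]
The first two terms are controlled by \eqref{flat}. By the Cauchy--Schwarz inequality, $\|D^2\|_{\cC}\lesssim L^n(\log L)^2\|R_K^2\|_{\cC}$.

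For the last term, note that $\phi(t')\le\phi(t)+2\int_{t'}^t\rho\,ds/s$ when $t'<t$. Thus $\phi$ is locally of bounded variation, the singular part of $d\phi$ is nonnegative, and $\phi'\ge-2\rho/t$ a.e. It follows that, for a.e.\ $x$,
\[
\Psi(t)=\phi(t)^2+4\int_0^t\phi\rho\,\frac{ds}s
\]
is finite and nondecreasing. Since $(\phi(Lt)-\phi(t))_+^2\le\Psi(Lt)-\Psi(t)$, we obtain
\[
\int_0^r\big(\phi(Lt)-\phi(t)\big)_+^2\,\frac{dt}t\le\Psi(Lr)\log L .
\]
By \eqref{flat}, the average of $\Psi(Lr)$ over a ball of radius $r$ is $\lesssim L^n$.
\end{proof}

We call a bounded measurable complex tensor $\fB$ on $\R^n$, acting on gradients of vector valued functions, \emph{elliptic} if $\operatorname{Re}\fB\xi\cdot\bar\xi\ge c_0|\xi|^2$ for some $c_0>0$. The constants in the next two statements depend only on the dimensions, $c_0$ and $\|\fB\|_\infty$.

\begin{lemma}\label{energy}
Let $\fB$ be elliptic, let $s>0$, and let $g,F$ be uniformly locally in $L^2(\R^n)$. The equation $U=s^2\dv(\fB\nabla U+F)+g$ has a unique solution that is uniformly locally in $W^{1,2}$. If $\mu>0$ is small, $H\subset\R^n$ is compact and $w=\exp(-\mu\dist(\cdot,H)/s)$, then
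\[
\int\big(|U|^2+s^2|\nabla U|^2\big)w\le C\int\big(|g|^2+s^2|F|^2\big)w .
\]
\end{lemma}

\begin{proof}
Test with $w\bar U$ and absorb the terms containing $\nabla w$. This gives the estimate and uniqueness. For existence, truncate the data, apply the Lax--Milgram lemma, and pass to the limit using the estimate.
\end{proof}

We use the solution of the Kato problem \cite{AHLMT}, for systems, in its quadratic form.

\begin{theorem}[\cite{AHMT,AKM}]\label{kato}
If $\fB$ is elliptic and $F\in L^2(\R^n)$, then
\[
\int_0^\infty\big\|s(I-s^2\dv\fB\nabla)^{-1}\dv F\big\|_2^2\,\frac{ds}s\le C\|F\|_2^2 .
\]
\end{theorem}

The $A_\infty$ property will come from the following criterion.

\begin{theorem}[\cite{KKiPT}]\label{crit}
If $\|t^2|\nabla u|^2\|_{\cC}\le C$ for every solution of $\dv\bA\nabla u=0$ in $\R^{n+1}_+$ with $|u|\le1$, then the harmonic measure of $\dv\bA\nabla$ is in $A_\infty$.
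\end{theorem}

\begin{definition}
For a small fixed $\mu>0$ and a function $f$ on $\R^{n+1}_+$, put
\[
f^*(x,t)=\Big(t^{-n}\int|f(y,t)|^2\exp(-\mu|x-y|/t)\,dy\Big)^{1/2}.
\]
We write $f\in\cU$ if $f^*$ is bounded, that is, if the $L^2$ averages of $f(\cdot,t)$ over balls of radius $t$ are uniformly bounded. We write $f\in\cS$ if $f\in\cU$ and $\||f|^2\|_{\cC}<\infty$.
\end{definition}

These classes do not depend on $\mu$, and all memberships below come with uniform bounds. By Fubini's theorem, $|f|^2$ and $(f^*)^2$ have comparable Carleson norms. Also, $f^*(\cdot,t)$ varies by a bounded factor on each ball of radius $t$. Therefore
\begin{equation}\label{rules}
f\in\cS,\ g^*\lesssim f^*\ \Longrightarrow\ g\in\cS;\qquad f\in\cS,\ h\in\cU\ \Longrightarrow\ f^*h\in\cS .
\end{equation}
Since $t|\partial_t\tA|+|\tA-A_\flat|\lesssim R_c^*$ and $R_c\in\cS$, we get
\begin{equation}\label{small}
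\big(t|\partial_t\tA|+|\tA-A_\flat|\big)h\in\cS\qquad\text{for all }h\in\cU .
\end{equation}

Fix an even function $0\le\chi\in C_c^\infty(B(0,2))$ with integral one which is positive on $\overline{B(0,1)}$. For a kernel $\vartheta$ we write $\vartheta_t=t^{-n}\vartheta(\cdot/t)$. Finally, let
\[
\cA F(x)=\Big(\iint_{|y-x|<t}|F|^2\,\frac{dy\,dt}{t^{n+1}}\Big)^{1/2}.
\]
For $1<p<\infty$, the $L^p$ norms of $\cA F$ and $NF$ are independent of the aperture, up to constants, and
\begin{align}
\iint|FG|\,\frac{dx\,dt}t&\lesssim\|\cA F\|_p\|\cA G\|_{p'},\label{T1}\\
\|\cA(EF)\|_p&\lesssim\|NF\|_p\qquad(E\in\cS,\ F\text{ continuous}),\label{T2}\\
\|\cA(h\,(\vartheta_t*g))\|_p&\lesssim\|g\|_p\qquad\big(h\in\cU,\ \vartheta\in C_c^\infty,\ \textstyle\int\vartheta=0\big).\label{T3}
\end{align}
See \cite{CMS} for \eqref{T1} and \cite{CV} for \eqref{T2}. For \eqref{T3}, bound the supremum of $\vartheta_t*g$ on $B(x,t)$ by $L^2$ averages of its scaled derivatives, and apply the Littlewood--Paley inequality.

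\section{Proofs of the Theorems}

For a field $P:\R^{n+1}_+\to\R^n$, put
\[
V_P=(\partial_tP,\,-\dv_xP).
\]
This field is divergence free. Theorems \ref{main} and \ref{var} will be deduced from the following result, which is proved in Section \ref{sec5}.

\begin{theorem}\label{almost}
Assume \eqref{prod} or \eqref{rvar}. For $1\le j\le n+1$ there are $G_j\in W^{1,2}_{\rm loc}(\R^{n+1}_+)$, $P_j$ and $E_j$, with $\nabla G_j,\,P_j/t,\,V_{P_j}\in\cU$ and $E_j\in\cS$, such that
\begin{align*}
|G_j-x_j|&\lesssim t,&\bA\nabla G_j&=V_{P_j}+E_j\qquad(j\le n),\\
G_{n+1}&\approx t,&\bA\nabla G_{n+1}&=e+V_{P_{n+1}}+E_{n+1}.
\end{align*}
\end{theorem}

Both hypotheses are invariant under transposition, so the theorem also applies to $\bA^T$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{var}]
\emph{Step 1: the $A_\infty$ property.} Let $\dv\bA\nabla u=0$ and $|u|\le1$. By Theorem \ref{almost} for $\bA^T$, there is $G\approx t$ with $\bA^T\nabla G=V+E$, where $V\in\cU$ is divergence free and $E\in\cS$. Let $B\subset\R^n$ be a ball of radius $r$. Take a cutoff $0\le\zeta\le1$ which equals $1$ on $B\times(2\varepsilon,r)$, is supported in $2B\times[\varepsilon,2r]$, and satisfies $|\nabla\zeta|\lesssim r^{-1}+\varepsilon^{-1}1_{\{t<2\varepsilon\}}$. Test the equation with $uG\zeta^2$ and use $\iint V\cdot\nabla(u^2\zeta^2)=0$. This gives
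\[
\iint G\zeta^2\bA\nabla u\cdot\nabla u=\iint u^2\zeta V\cdot\nabla\zeta-\iint u\zeta^2E\cdot\nabla u-2\iint uG\zeta\bA\nabla u\cdot\nabla\zeta .
\]
By Young's inequality,
\[
\iint t\zeta^2|\nabla u|^2\lesssim\iint\Big(|V||\nabla\zeta|+\frac{\zeta^2|E|^2}t+t|\nabla\zeta|^2\Big)\lesssim|B| .
\]
Let $\varepsilon\to0$ and apply Theorem \ref{crit}. The same argument applies to $\cL^*$.

\emph{Step 2: an extension of the boundary data.} Let $1<p<2$ and $q=p'$, and assume $\mathcal D_q$ for $\cL^*$. From now on $G_j,P_j,E_j$ are the objects associated with $\bA$. Given $f\in C_c^\infty(\R^n)$, let $u$ be the finite energy solution with trace $f$. Put $f_t=\chi_t*f$ and
\[
v=f_t+\sum_{j\le n}(G_j-x_j)\,\partial_jf_t,\qquad \Theta=|\partial_tf_t|+t|\nabla\nabla_xf_t| .
\]
Since $\chi$ is even, $\Theta$ is bounded by a finite sum of terms $|\vartheta_t*\partial_if|$ with $\int\vartheta=0$. We have $\nabla v=\sum_j\partial_jf_t\nabla G_j+O(\Theta)$. Hence $\bA\nabla v=V_P+E$, where $P=\sum_j\partial_jf_t\,P_j$ and
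\[
|E|\lesssim\sum_{j\le n}\Big(|E_j||\nabla_xf_t|+\big(1+|P_j|/t\big)\Theta\Big).
\]
It follows that $\tN(\nabla v)\lesssim\mathcal M(\nabla f)$ and, by \eqref{T2} and \eqref{T3}, that $\|\cA E\|_p\lesssim\|\nabla f\|_p$.

The function $|\nabla_xf_t|+\Theta$ is bounded by $C_f(1+t)^{-n-1}$ and vanishes for $|x|>C_f+2t$. So $\nabla v$, $E$ and $V_P$ belong to $L^2(\R^{n+1}_+)$, and $v$ has trace $f$. Thus $z=u-v$ lies in the completion $\dot W^{1,2}_0$ of $C_c^\infty(\R^{n+1}_+)$ in the energy norm, and $-\dv\bA\nabla z=\dv E$. It remains to prove that
\begin{equation}\label{goal}
\|\tN(\nabla z)\|_p\lesssim\|\cA E\|_p .
\end{equation}

\emph{Step 3: duality.} Consider the Whitney cubes $I=\Delta_I\times[\ell_I,2\ell_I)$, where $\Delta_I$ is a dyadic cube of side $\ell_I$. For a large fixed $K$, put
\[
z^\natural(x)=\sup_{I:\,x\in K\Delta_I}\ \ell_I^{-n-2}\iint_I|z| .
\]
Caccioppoli's inequality, in its standard form with an $L^1$ average of $z$, gives $\|\tN(\nabla z)\|_p\lesssim\|z^\natural\|_p+\|\cA E\|_p$. By monotone convergence we may restrict the supremum to finitely many cubes. Choose disjoint sets $F_I\subset K\Delta_I$, covering the set where $z^\natural>0$, such that the supremum is attained at $I$ on $F_I$. Let $g\ge0$ with $\|g\|_q=1$, and put
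\[
c_I=\int_{F_I}g,\qquad \nu=\sum_Ic_I\ell_I^{-n-2}1_I\operatorname{sgn}z .
\]
Let $w\in\dot W_0^{1,2}$ solve $-\dv\bA^T\nabla w=\nu$. By \eqref{T1},
\begin{equation}\label{dual}
\int z^\natural g=\iint z\nu=-\iint E\cdot\nabla w\lesssim\|\cA E\|_p\,\|\cA(t\nabla w)\|_q .
\end{equation}

Let $\omega_*$ be the harmonic measure of $\dv\bA^T\nabla$. The solution in $\dot W^{1,2}_0$ with source $1_I$ is nonnegative and $\lesssim\ell_I^2\,\omega_*^X(\Delta_I)$. Indeed, this holds on $\bar I$ by the energy estimate, local boundedness and $\omega_*^X(\Delta_I)\gtrsim1$, and it holds elsewhere by the maximum principle. Therefore
\[
|w(X)|\lesssim\int g_0\,d\omega_*^X,\qquad g_0=\sum_Ic_I|\Delta_I|^{-1}1_{\Delta_I}.
\]
For $\varphi\ge0$ we have $\int g_0\varphi\lesssim\int g\,\mathcal M\varphi\lesssim\|\varphi\|_p$. So $\|g_0\|_q\lesssim1$, and $\mathcal D_q$ gives $\|Nw\|_q\lesssim1$.

\emph{Step 4: the area function of $w$.} Let $\zeta=\zeta(t)\in[0,1]$ be smooth, equal to $1$ on $[2\varepsilon,1/\varepsilon]$ and supported in $[\varepsilon,2/\varepsilon]$, with $t|\zeta'|\lesssim1$. Put $S=\|\cA(\zeta t\nabla w)\|_q$. This is finite, because the area function in question lies in $L^2\cap L^\infty$. Let $b=(q/2)'$, so that $1/b+2/q=1$. Take $0\le\varphi\in C_c^\infty(\R^n)$ with $\|\varphi\|_b=1$, and put $\varphi_t=\chi_t*\varphi$ and $\Phi=\zeta^2\varphi_t$. By duality,
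\[
S^2\lesssim\sup_\varphi\iint t\Phi|\nabla w|^2 .
\]
Write $G,P,E'$ for $G_{n+1},P_{n+1},E_{n+1}$. Testing with $wG\Phi$ gives
\[
\iint G\Phi\,\bA^T\nabla w\cdot\nabla w=\iint\nu wG\Phi-\iint wG\bA^T\nabla w\cdot\nabla\Phi-\iint w\Phi\nabla w\cdot(e+V_P+E').
\]
We have $\partial_t\varphi_t=\dv_x\tilde\varphi_t$, where $\tilde\varphi_t=-(x\chi)_t*\varphi$ and the kernel $x\chi$ has mean zero. Integration by parts, after approximating $w^2$ by smooth functions in $W^{1,2}_{\rm loc}$, yields
\begin{align*}
\iint w\Phi\,\partial_tw&=-\iint w^2\zeta\zeta'\varphi_t+\iint\zeta^2w\nabla_xw\cdot\tilde\varphi_t,\\
\iint w\Phi\nabla w\cdot V_P&=\iint w\big(\partial_tw\,\nabla_x\Phi-\partial_t\Phi\,\nabla_xw\big)\cdot P .
\end{align*}
Consequently
\begin{equation}\label{three}
\iint t\Phi|\nabla w|^2\lesssim\iint t|\nu w|\varphi_t+\iint w^2|\zeta'|\varphi_t+\iint\zeta|\nabla w||w|\,\Xi,
\end{equation}
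where
\[
\Xi=|E'|\varphi_t+|\tilde\varphi_t|+\big(1+|P|/t\big)\big(t|\nabla\varphi_t|+t|\zeta'|\varphi_t\big).
\]
With a large enough aperture, the first two integrals on the right of \eqref{three} are bounded by
\[
C\int(g+Nw)\,Nw\,\mathcal M\varphi\lesssim1 .
\]
By \eqref{T2}, \eqref{T3} and the support properties of $\zeta'$, we have $\|\cA\Xi\|_b\lesssim1$. By \eqref{T1}, the third integral is then $\lesssim S\|Nw\|_q\|\cA\Xi\|_b\lesssim S$. Thus $S^2\lesssim1+S$. Letting $\varepsilon\to0$ gives $\|\cA(t\nabla w)\|_q\lesssim1$, and \eqref{goal} follows from \eqref{dual}.
\end{proof}

As in \cite{CFK,FKP}, the singular examples come from a planar map. The point here is that each factor of a Riesz product can be switched on and off slowly.

\begin{proof}[Proof of Theorem \ref{sharp}]
The first assertion follows from Theorem \ref{main}. Suppose that $\int_0^1\alpha\beta\,dt/t=\infty$, and first let $n=1$. Put $t_0=1$. Since $\int_0^1\beta\,dt/t=\infty$, we can choose $t_j<s_j<t_{j-1}$ successively so that
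\[
\int_{t_j}^{s_j}\beta\,\frac{d\tau}\tau=\int_{s_j}^{t_{j-1}}\beta\,\frac{d\tau}\tau=4\alpha(t_j).
\]
The bound $\beta(\tau)\le\alpha(t_j)(\tau/t_j)^{1/2}$ for $\tau\ge t_j$ shows that $s_j\ge9t_j$. Hence the integers $\lambda_j=\lceil1/s_j\rceil$ satisfy $\lambda_{j+1}\ge4\lambda_j$. Moreover,
\[
\int_0^1\alpha\beta\,\frac{dt}t\le8\sum_{j\ge1}\alpha(t_{j-1})\alpha(t_j),
\]
so $\sum\alpha(t_j)^2=\infty$.

For a small $\varepsilon>0$, put $a_j=4\varepsilon\alpha(t_j)$ and $k_j(x)=\prod_{i\le j}(1+a_i\cos\lambda_ix)$, with $k_0=1$. From $\log(1+s)\le s-s^2/4$ for $|s|\le1/2$, we get
\[
\log k_j\le-\tfrac18\sum_{i\le j}a_i^2+\sum_{i\le j}\big(a_i\cos\lambda_ix-\tfrac18a_i^2\cos2\lambda_ix\big).
\]
The last sum has norm $\lesssim(\sum_{i\le j}a_i^2)^{1/2}$ in $L^2(0,2\pi)$. Hence $k_j\to0$ in measure on bounded sets.

We need a good primitive of $k_{j-1}\cos\lambda_jx$. For $y\ge0$ and $0\le a\le1/2$,
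\[
|1+a\cos\lambda(x+iy)|\le(1+a\cos\lambda x)\exp(\lambda y).
\]
Since $\sum_{i<j}\lambda_i\le\lambda_j/3$, the function
\[
H_j(x)=\operatorname{Re}\Big(-i\int_0^\infty k_{j-1}(x+iy)\exp\big(i\lambda_j(x+iy)\big)\,dy\Big)
\]
satisfies $H_j'=k_{j-1}\cos\lambda_jx$ and $|H_j|\le2k_{j-1}/\lambda_j$.

Define
\[
p_j(t)=\varepsilon\int_{[t,\infty)\cap[s_j,t_{j-1}]}\beta\,\frac{d\tau}\tau,\qquad
q_j(t)=\varepsilon\int_{[t,\infty)\cap[t_j,s_j]}\beta\,\frac{d\tau}\tau .
\]
Both go from $0$ to $a_j$ as $t$ decreases. Let
\[
k=\prod_j(1+p_j\cos\lambda_jx),\qquad w=\prod_j(1+q_j\cos\lambda_jx),
\]
and consider the locally Lipschitz map
\[
F=(F_1,F_2)=\Big(x+\sum_jp_j(t)H_j(x),\ tw\Big).
\]
It is the identity for $t\ge1$. For $t_j\le t\le t_{j-1}$ we have $\partial_xF_1=k$, $w\approx k_{j-1}$, and
\[
\frac kw=\frac{1+p_j\cos\lambda_jx}{1+q_j\cos\lambda_jx},\qquad \Big|\log\frac kw\Big|\lesssim\varepsilon\alpha(t),\qquad t\Big|\partial_t\log\frac kw\Big|\lesssim\varepsilon\beta(t).
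\]
Since $\lambda_jt\ge1$ where $p_j'\ne0$, we also have $|\partial_tF_1|\lesssim\varepsilon\beta(t)w$. Clearly $|\partial_tF_2-w|\lesssim\varepsilon\beta(t)w$. Finally, $\lambda_i\le2/\tau$ for $\tau\le s_i$, so
\[
\frac{|\partial_xF_2|}w\lesssim t\sum_iq_i(t)\lambda_i\lesssim\varepsilon t\int_t^1\frac{\beta(\tau)}{\tau^2}\,d\tau\lesssim\varepsilon\beta(t).
\]
Thus $DF=w\,[\operatorname{diag}(k/w,1)+O(\varepsilon\beta)]$, and the symmetric matrix
\[
A=\det DF\,(DF^TDF)^{-1}=\operatorname{diag}(w/k,k/w)+O(\varepsilon\beta)
\]
is elliptic. At the heights $t_j$ and $s_j$ we define $A$ to be the diagonal term, which is continuous in $t$. The estimates above give $\osc^\perp A\lesssim\varepsilon\beta$ and $\osc A\lesssim\varepsilon\alpha$. So the required bounds hold when $\varepsilon$ is small. For $n>1$, take $x=x_1$ and add the Laplacian in the remaining variables.

Since $A\nabla F_2=(-\partial_tF_1,\partial_xF_1)$, the positive function $F_2$ is a solution. It vanishes continuously on the boundary, because $F_2\le9^{1-j}(1+4\varepsilon)^j$ for $t_j\le t\le t_{j-1}$. Fix a pole $X_0$. The comparison principle and the estimate of harmonic measure by the Green function \cite{CFMS} give, for $x$ in a bounded set and $j$ large,
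\[
t_j^{-n}\,\omega^{X_0}\big(B(x,t_j)\big)\approx F_2(x_1,t_j)/t_j=k_j(x_1).
\]
A subsequence of $k_j$ tends to zero a.e. Hence the Lebesgue density of $\omega^{X_0}$ vanishes a.e., and $\omega^{X_0}$ is singular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The case $s\le1$ of (1) follows from Theorem \ref{main}, because $\osc A$ and $\osc^\perp A$ are bounded. For $s>1$, use Theorem \ref{sharp} with $\alpha=1$ and $\beta=(2+\log\frac1t)^{-1}$.

For (2), average this example as in \eqref{moll}. Then $\tA=I$ for $t>3$, and $t|\partial_t\tA|+|\tA-A|\lesssim\beta(\min(t,1))$. Since $\int_0^1\beta^2\,dt/t<\infty$, Theorem \ref{pert} shows that the harmonic measure of $\dv\tA\nabla$ cannot be in $A_\infty$.

For (3), take $\alpha=\beta=(2+\log\frac1t)^{-1/2}$. Then $|A-I|\lesssim\beta$. Differentiating the entries of $DF/w$ shows that $t|\partial_tA|\lesssim\beta$ away from the heights $t_j,s_j$. A dyadic interval $[2^{-m-1},2^{-m}]$ contains a bounded number of these heights. So the variation of $A$ on it, in the supremum norm, is $\lesssim(1+m)^{-1/2}$, and so is $|A-I|$. The supremum in \eqref{rvar} is therefore $\lesssim\sum_m(1+m)^{-r/2}$, which is finite for $r>2$.
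\end{proof}

\section{Proof of Theorem \ref{almost}}\label{sec5}

Let $\cK'$ be a closed neighborhood of $\cK$, of some radius $\varepsilon_0>0$, in the space of complex matrices. Let $\fB(x,M)$ and $\fF(x,M)$ be measurable in $x$, complex affine in $M$, and bounded on $\R^n\times\cK'$. Assume that $\fB$ is uniformly elliptic there. For a Borel function $Y:\R^n\to\cK'$ and $s>0$, let $U_s[Y]$ be the solution, given by Lemma \ref{energy}, of
\begin{equation}\label{sys}
U=s^2\dv\big(\fB(x,Y(x))\nabla U+\fF(x,Y(x))\big).
\end{equation}
Put $\gamma_s[Y]=U_s[Y]/s$. By Lemma \ref{energy}, the $L^2$ averages of $\gamma_s[Y]$ and $\nabla U_s[Y]$ over balls of radius at least $s$ are bounded. The same lemma and a Neumann series show that $U_s[Y]$ depends holomorphically on $Y\in L^\infty$, and smoothly on $s$, in the uniformly local $W^{1,2}$ norm.

\begin{theorem}\label{diag}
Under \eqref{prod} or \eqref{rvar}, the function $(x,t)\mapsto\gamma_t[\tA(\cdot,t)](x)$ belongs to $\cS$.
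\end{theorem}

We postpone the proof to Section \ref{sec51} and first deduce Theorem \ref{almost}.

\begin{proof}[Proof of Theorem \ref{almost}]
\emph{Step 1: the correctors.} Put $\bB=J\tA J^T$ and let $0<\eta<1$. For $1\le j\le n+1$ and each $t>0$, let $\theta=\theta_j(\cdot,t)$ be the solution of the scalar equation
\begin{equation}\label{corr}
\theta=(\eta t)^2\dv_xW^\parallel,\qquad W=W_j=\bB(\cdot,t)(e_j+\nabla_x\theta).
\end{equation}
Apply Lemma \ref{energy} with $s=\eta t$, and then the De Giorgi--Moser local bound on balls of radius $s$. We obtain, with $C$ independent of $\eta$,
\begin{equation}\label{sup}
|\theta|\le C\eta t,\qquad t^{-n}\int_{B(x,2t)}|W(\cdot,t)|^2\le C .
\end{equation}
Let $m=m_j=\chi_t*W^\perp$, which is a bounded function. For $j=n+1$ we have
\[
W^\perp=W\cdot(e+\nabla_x\theta)+\frac{\theta^2}{(\eta t)^2}-\dv_x(\theta W^\parallel).
\]
The first term is bounded below by the ellipticity constant of $\bB$. By \eqref{sup}, the convolution of the last term with $\chi_t$ is $O(\eta)$. We now fix $\eta$ so small that
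\[
m_{n+1}\approx1,\qquad|\theta_{n+1}|\le t/2 .
\]

\emph{Step 2: Carleson estimates.} Fix $j$, and define
\[
\kappa=(I-t^2\Delta_x)^{-1}W^\perp,\qquad h=t\nabla_x\kappa,\qquad\text{so that}\qquad W^\perp=\kappa-t\dv_xh .
\]
For a constant $a>0$, the pair $U=(\theta,v)$ with $v=ath$ solves the triangular system
\[
\theta=t^2\dv_x\big(\eta^2W^\parallel\big),\qquad v_i=t^2\dv_x\big(\nabla_xv_i+aW^\perp e_i\big),\quad1\le i\le n .
\]
Since $W=J\tA J^T(e_j+\nabla_x\theta)$, this system has the form \eqref{sys} with $s=t$ and $Y=\tA(\cdot,t)$. It is elliptic on $\cK'$ if $a/\eta$ and $\varepsilon_0$ are small. By Theorem \ref{diag}, $U/t\in\cS$. Also $\nabla_xU\in\cU$.

Differentiating the system in $t$ gives
\[
\partial_tU=t^2\dv_x\big(\fB\nabla_x\partial_tU+(\partial_t\fB)\nabla_xU+\partial_t\fF\big)+2U/t,
\]
where $|\partial_t\fB|+|\partial_t\fF|\lesssim|\partial_t\tA|$. Take the constant $\mu$ in the definition of $f^*$ small enough for Lemma \ref{energy} to apply. Then
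\[
(\partial_tU)^*+(t\nabla_x\partial_tU)^*\lesssim(U/t)^*+\big(t|\partial_t\tA|(1+|\nabla_xU|)\big)^* .
\]
By \eqref{rules} and \eqref{small}, we conclude that
\begin{equation}\label{list}
\theta/t,\quad\partial_t\theta,\quad t\partial_tW,\quad h,\quad t\partial_th\quad\in\ \cS .
\end{equation}

For $\vartheta\in C_c^\infty$ we have $|\vartheta_t*(t\dv_xh)|\lesssim h^*$. If in addition $\int\vartheta=0$, Poincar\'e's inequality gives $|\vartheta_t*\kappa|\lesssim h^*$, and hence $|\vartheta_t*W^\perp|\lesssim h^*$. Apply this to the kernels $\nabla\chi$ and $\dv(x\chi)$, which arise when $\chi_t$ is differentiated. Poincar\'e's inequality also gives $(\chi_t*\kappa-\kappa)^*\lesssim h^*$. Altogether,
\begin{equation}\label{mest}
t|\nabla m|\lesssim h^*+(t\partial_tW)^*,\qquad m-\kappa\in\cS .
\end{equation}

\emph{Step 3: the flux identity.} Let $d$ be a bounded function with $t|\nabla d|\lesssim f^*$ for some $f\in\cS$. Put $P=td\,(W^\parallel+h)$, so that $P/t\in\cU$. By \eqref{corr},
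\begin{align*}
\partial_tP&=dW^\parallel+dh+t\partial_td\,(W^\parallel+h)+d\,t\partial_t(W^\parallel+h),\\
-\dv_xP&=d(W^\perp-m)+d(m-\kappa)-\frac{d\,\theta}{\eta^2t}-t\nabla_xd\cdot(W^\parallel+h).
\end{align*}
By \eqref{rules}, \eqref{list} and \eqref{mest}, all terms on each right-hand side except the first belong to $\cS$. Thus $V_P\in\cU$ and
\begin{equation}\label{flux}
d\,W_j\equiv d\,m_j\,e+V_P\pmod{\cS}.
\end{equation}

\emph{Step 4: the functions $G_j$.} Define
\[
G_{n+1}=\frac{t+\theta_{n+1}}{m_{n+1}},\qquad G_j=x_j+\theta_j-m_jG_{n+1}\quad(j\le n).
\]
Then $G_{n+1}\approx t$ and $|G_j-x_j|\lesssim t$. By \eqref{list} and \eqref{mest}, modulo $\cS$,
\[
\nabla G_{n+1}\equiv\frac{e+\nabla_x\theta_{n+1}}{m_{n+1}},\qquad\nabla G_j\equiv e_j+\nabla_x\theta_j-m_j\nabla G_{n+1}.
\]
In particular these gradients belong to $\cU$. By \eqref{small} we may replace $\bA$ by $\bB$ modulo $\cS$, and so
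\[
\bA\nabla G_{n+1}\equiv\frac{W_{n+1}}{m_{n+1}},\qquad\bA\nabla G_j\equiv W_j-\frac{m_j}{m_{n+1}}W_{n+1}.
\]
Apply \eqref{flux} with $d=1/m_{n+1}$, $d=1$ and $d=m_j/m_{n+1}$. The multiples of $e$ add up to $e$ for $G_{n+1}$, and they cancel for $G_j$ when $j\le n$.
\end{proof}

\subsection{Proof of Theorem \ref{diag}}\label{sec51}

Membership in $\cU$ has already been noted. For $B=B(x_0,t)$ and a function $f=f(x,s)$, write
\[
\|f\|_{B}=\Big(\frac1{|B|}\int_0^t\!\!\int_B|f(x,s)|^2\,\frac{dx\,ds}s\Big)^{1/2}.
\]
Fix an integer $N_1>N_0$, with $N_0$ as in Lemma \ref{tails}. We denote by $\gamma'_s[Y]Z$ the derivative of $\gamma_s$ at $Y$ in the direction $Z$.

\begin{lemma}\label{lip}
If $Y$ takes values in $\cK'$, then $\|\gamma[Y]\|_B\lesssim1$. If $Y$ takes values in $\cK$ and $Z$ is bounded, then
\begin{equation}\label{der}
\|\gamma'[Y]Z\|_B\lesssim\sum_{i\ge0}2^{-N_1i}\sup_{2^iB}|Z| .
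\end{equation}
If $Y_0$ and $Y_1$ take values in $\cK$, the same bound holds for $\|\gamma[Y_1]-\gamma[Y_0]\|_B$, with $Z=Y_1-Y_0$.
\end{lemma}

\begin{proof}
Split $\fF(\cdot,Y)$ into its parts on $2B$ and off $2B$. Theorem \ref{kato} handles the first part. For $s\le t$, Lemma \ref{energy} with $H=\bar B$ bounds the contribution of the second part to $\int_B|\gamma_s|^2$ by
\[
C\int_{(2B)^c}\exp(-\mu\dist(x,B)/s)\,dx\lesssim|B|\,s/t .
\]
This proves the first assertion.

Split $Z$ in the same way. Apply Cauchy's formula to $z\mapsto\gamma[Y+zZ1_{2B}]$ on a circle of radius comparable to $\varepsilon_0/\sup_{2B}|Z|$. The first assertion then gives $\|\gamma'[Y](Z1_{2B})\|_B\lesssim\sup_{2B}|Z|$.

The derivative $U'$ of $U_s$ in the direction $Z1_{(2B)^c}$ solves $U'=s^2\dv(\fB\nabla U'+F)$, where $|F|\lesssim1_{(2B)^c}|Z|(1+|\nabla U_s[Y]|)$. By Lemma \ref{energy},
\[
\int_B|U'/s|^2\lesssim\sum_{i\ge2}|2^iB|\,\exp(-\mu2^{i-2}t/s)\,\sup_{2^iB}|Z|^2 .
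\]
Integration with respect to $ds/s$ over $(0,t)$ completes the proof of \eqref{der}. The last assertion follows by integrating along the segment from $Y_0$ to $Y_1$, since $\cK$ is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag} under \eqref{prod}]
We first treat constant matrices $M$. Note that $\gamma_s[M]$ need not vanish, because $\fB$ and $\fF$ depend on $x$ through $\nabla\psi$. Let $\varrho_0$ be a smooth radial bump function of integral one, supported in the ball of radius $\varepsilon_0$ in the space of complex matrices. For $M\in\cK$, put
\[
g_s(x,M)=\int\gamma_s[M'](x)\,\varrho_0(M-M')\,dM',\qquad\Gamma_s(x)^2=\int_{\cK'}|\gamma_s[M'](x)|^2\,dM' .
\]
The mean value property of holomorphic functions gives $g_s(\cdot,M)=\gamma_s[M]$ a.e., for each $M$. Moreover, $g_s(x,M)$ and its first two derivatives in $M$ are $\lesssim\Gamma_s(x)$. By Lemma \ref{lip}, $\|\Gamma\|_B\lesssim1$ for every ball $B$.

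We now separate the scale $s$ of the resolvent from the height $t$ at which the coefficients are frozen. For $0<s\le t$, let
\[
D(x,s,t)=\gamma_s[\tA(\cdot,t)](x)-g_s\big(x,\tA(x,t)\big).
\]
Put $\tilde O=\sum_{i\ge0}2^{-N_1i}O_{2^i}$ and $\tilde R=\sum_{i\ge0}2^{-N_1i}R_{2^i}$. Since $O_K$ and $R_K$ increase with $K$, Lemma \ref{tails} gives $\|\tilde O\tilde R\|_{\cC}\lesssim1$. We claim that
\begin{equation}\label{two}
\|D(\cdot,\cdot,t)\|_{B(x_0,t)}\lesssim\tilde O(x_0,t),\qquad\|t\partial_tD(\cdot,\cdot,t)\|_{B(x_0,t)}\lesssim\tilde R(x_0,t).
\end{equation}
For the first estimate, put $M_0=\tA(x_0,t)$ and write
\[
D=\big(\gamma_s[\tA(\cdot,t)]-\gamma_s[M_0]\big)+\big(g_s(x,M_0)-g_s(x,\tA(x,t))\big).
\]
Lemma \ref{lip} applies to the first difference. On $B(x_0,t)$, the second difference is $\lesssim O_1(x_0,t)\Gamma_s(x)$. For the second estimate, observe that on the same ball
\[
|t\partial_tD|\le\big|\gamma_s'[\tA(\cdot,t)]\big(t\partial_t\tA(\cdot,t)\big)\big|+CR_1(x_0,t)\Gamma_s(x),
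\]
and use \eqref{der}. This proves \eqref{two}.

Let $B$ be a ball of radius $r$. For fixed $s$, the map $t\mapsto D(\cdot,s,t)$ is $C^1$ into $L^2(B)$. Hence
\[
\int_B|D(x,s,s)|^2\,dx\le\int_B|D(x,s,r)|^2\,dx+2\int_s^r\!\!\int_B|D|\,|t\partial_tD|\,\frac{dx\,dt}t .
\]
Integrate with respect to $ds/s$ over $(0,r)$ and change the order of integration. For $t\le r$, the integral of a nonnegative function over $B$ is at most the integral, over $x_0\in2B$, of its averages on $B(x_0,t)$. The Cauchy--Schwarz inequality and \eqref{two} therefore give
\[
\int_0^r\!\!\int_B|D(x,s,s)|^2\,\frac{dx\,ds}s\lesssim|B|+\int_0^r\!\!\int_{2B}\tilde O(x_0,t)\,\tilde R(x_0,t)\,\frac{dx_0\,dt}t\lesssim|B| .
\]
Since $|\gamma_s[\tA(\cdot,s)](x)|\le|D(x,s,s)|+C\Gamma_s(x)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag} under \eqref{rvar}]
We use a chaining argument. By Minkowski's inequality, the continuous path $Y(t)=\tA(\cdot,t)$ has finite $r$-variation in the supremum norm. For each $m\ge0$, we can therefore split $(0,\infty)$ into at most $C2^{mr}$ intervals, on each of which $Y$ oscillates by at most $2^{-m}$. Let $Y_m$ be constant on each of these intervals and equal there to one of the values that $Y$ takes on the interval.

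The pair $(Y_m,Y_{m+1})$ is constant on each of at most $C2^{mr}$ intervals, and $|Y_{m+1}-Y_m|\le2^{1-m}$. Applying Lemma \ref{lip} on each interval gives, for every ball $B$,
\[
\big\|\gamma_s[Y_{m+1}(s)]-\gamma_s[Y_m(s)]\big\|_B^2\lesssim2^{mr}4^{-m},\qquad\big\|\gamma_s[Y_0(s)]\big\|_B\lesssim1 .
\]
For each $s$, $\gamma_s[Y_m(s)]$ converges to $\gamma_s[Y(s)]$ in $L^2(B)$. Since $r<2$, the triangle inequality and Fatou's lemma yield
\[
\|\gamma_s[Y(s)]\|_B\lesssim1+\sum_{m\ge0}2^{m(r/2-1)}\lesssim1 .\qedhere
\]
\end{proof}

\end{document}
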